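\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}
\newtheorem{example}[theo]{Example}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\PP{\mathbb{P}}
\def\cO{\mathcal{O}}
\def\cL{\mathcal{L}}
\def\cP{\mathcal{P}}
\def\cR{\mathcal{R}}
\def\cC{\mathcal{C}}
\def\cM{\mathcal{M}}
\def\eps{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ini}{in}

\title[Euler characteristics on very general abelian varieties]
{Critical loci, balanced graphs, and Euler characteristics on very general abelian varieties}
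\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The degree of the Gauss map of a subvariety of an abelian variety counts the
critical points of a multivalued function; for a smooth subvariety it is the
absolute value of the Euler characteristic. We show that on a very general
abelian variety of dimension $g$ this degree is at least
$g^{(1/12-o(1))\log_2 g}$ for every proper subvariety of positive dimension,
whatever its dimension and singularities. Consequently, every simple perverse
sheaf other than a skyscraper or a shifted local system has superpolynomial
Euler characteristic. The same holds for very general abelian varieties with
real multiplication. The proof replaces the subvariety by the critical locus
of a pencil of one-forms, and this locus by a graph over the Novikov field.
The size of the graph is then estimated by means of partitions of unity with
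values in an exterior algebra.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The abelian varieties that we understand best come with a subvariety of small
topological complexity: a curve in its Jacobian, an Abel--Prym curve, the Fano
surface of a cubic threefold. It is an old problem to decide whether anything
comparable exists on a very general abelian variety of large dimension $g$.
For curves the problem was studied by Bardelli, Ciliberto and Verra
\cite{BCV} and by Pirola \cite{Pi}, who proved that the geometric genus is at
least $\frac12g(g-1)+1$ when $g\geq 4$. Known constructions give curves whose
genus is of the order of a power of $g!$. Tsimerman \cite[Question 1.1]{Ts}
asks where the truth lies, and Pirola's bound was still the one in use in the
recent paper \cite{Al}.

Our subject is the same problem for subvarieties of arbitrary dimension. The
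role of the genus is played by the \emph{Gauss degree} $\delta(X)$ of an
irreducible subvariety $X\subset A$. This is the number of smooth points
$x\in X$ at which a general form $\omega\in H^0(A,\Omega^1_A)$ vanishes on
$T_xX$. If $X$ is smooth, then $\delta(X)=(-1)^{\dim X}\chi_{\rm top}(X)$. By
the index formula of Franecki and Kapranov \cite{FK}, Gauss degrees determine
the Euler characteristics of all perverse sheaves on $A$. These are in turn
the dimensions of the representations in the Tannakian theory of Kr\"amer and
Weissauer \cite{KW}. The theta divisor of a general principally polarized
abelian variety has $\delta=g!$. The lower bounds we know of that apply to
arbitrary subvarieties are linear in $g$ (see \S\ref{ss:other}). We settle the
question of whether a very general abelian variety has \emph{any} proper
subvariety of positive dimension with Gauss degree polynomial in $g$: it has
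none.

Our non-Archimedean view of curves follows the work of Auroux, Efimov and Katzarkov
\cite{AEK} on mirror symmetry for curves. They discard a Landau--Ginzburg
model in favour of its critical locus. They work over the Novikov field, where
a curve is governed by a graph with arbitrary real edge lengths, and they
compute with data placed at the nodes. We too pass to a critical locus, that of the multivalued
function $\int\omega$ on $X$. As $\omega$ moves in a pencil, the critical
points trace out a curve. Over the Novikov field this curve gives a graph with
at most $\delta(X)$ essential vertices. The simplest case shows what to expect
of such a graph.

For $x\in\R^g$, write $\rk(x)$ for the dimension of the $\Q$-vector space
spanned by the coordinates of $x$. This function is subadditive, and it is at
most $1$ on real multiples of rational vectors.

\begin{example}\label{ex:jac}
Let $X$ be a generalized Tate curve of genus $g$ as in \cite{AEK}, built on a
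trivalent graph $G$ with edge lengths $\ell_e$, and let $A$ be its Jacobian.
Then $\delta(X)=2g-2$ is the number of vertices of $G$. An oriented edge $e$
has a class $u_e\in H^1(G,\Z)\cong\Z^g$, and the classes of the edges leaving a
vertex add up to zero. The valuations of the periods of $A$ are the sums
$\sum\ell_eu_e$ along cycles. A trivalent graph has an embedded cycle with
$O(\log g)$ edges, so some nonzero period has rank $O(\log g)$. By contrast, we
shall see that a very general abelian variety has a degeneration in which all
nonzero periods have rank $g$.
\end{example}

In general most cycles of the graph have period zero, so that short cycles
give no information. The structure that remains is the following.

\begin{defi}\label{def:network}
A {\bf network} in $\R^g$ is a finite graph $G$, possibly disconnected and with
loops or multiple edges, together with a {\bf slope} $u_e\in\Q^g$ and a {\bf
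displacement} $\tau_e\in\R\cdot u_e$ for each oriented edge $e$. Both change
sign when $e$ is reversed, and the slopes of the oriented edges leaving any
vertex add up to zero.

The displacement of a walk is the sum of those of its edges, and a {\bf
period} is the displacement of a closed walk. The network is {\bf
$\sigma$-wide} if every nonzero period $x$ has $\rk(x)\geq\sigma$. A {\bf
branch vertex} is a vertex at which the slopes span a space of dimension at
least $2$. The {\bf class} of the network is
$$[G]=\sum_e u_e\otimes\tau_e\ \in\ \Q^g\otimes_\Q\R^g,$$
where each edge is counted once, with either orientation.
\end{defi}

For an integer $\sigma\geq16$, put $k=\lfloor\log_8(\sigma/2)\rfloor$ and
\begin{equation}\label{eq:N}
N(\sigma)=8^{k(k-1)/4}\,(4k^3)^{-k/2}.
\end{equation}
Then $\log_2N(\sigma)=\frac1{12}(\log_2\sigma)^2-O(\log\sigma\,\log\log\sigma)$.
We prove:

\begin{theo}\label{thm:main}
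Let $A$ be a complex abelian variety of dimension $g\geq16$ which is either
\begin{enumerate}
\item very general, with a polarization of any given type, or
\item very general among those with real multiplication by a given totally
real field of degree $g$.
\end{enumerate}
Then every irreducible subvariety $X\subset A$ with $0<\dim X<g$ satisfies
$$\delta(X)\ \geq\ N(g)\ =\ g^{(1/12-o(1))\log_2g}.$$
\end{theo}

\begin{cor}\label{cor:main}
Let $A$ be as in Theorem \ref{thm:main}.
\begin{enumerate}
\item Every smooth subvariety $X$ with $0<\dim X<g$ has
$|\chi_{\rm top}(X)|\geq N(g)$.
\item A simple perverse sheaf $\cP$ on $A$ is a skyscraper sheaf, is a shifted
local system, or has $\chi(A,\cP)\geq N(g)$.
\item Let $f:Y\to A$ be a morphism from a smooth projective variety whose Betti
numbers add up to less than $N(g)$. Then all the sheaves $R^if_*\C$ are locally
constant outside a finite set. In particular $f$ is constant or surjective.
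\end{enumerate}
\end{cor}

\begin{remark}
A curve of geometric genus $h$ has $\delta\leq2h-2$. So the case of dimension
one says that $A$ is not a quotient of a Jacobian of dimension less than
$1+N(g)/2$, and the quantity in Tsimerman's question is not polynomially
bounded. In higher dimension we do not bound the genus of any curve on $X$.
The critical curve may have very large genus; what $\delta(X)$ controls is the
number of branch vertices of its graph.
\end{remark}

\begin{remark}
The theorem is of asymptotic interest only: $N(g)$ is smaller than the known
bounds unless $g$ is very large. It also does not determine the order of growth
of the least Gauss degree, which in case (1) lies between $N(g)$ and $g!$ for
principal polarizations.
\end{remark}

Section \ref{s:motivation} explains the idea of the argument and compares it
with earlier methods. In Section \ref{s:networks} we show that a $\sigma$-wide
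network of nonzero class has at least $N(\sigma)$ branch vertices. Section
\ref{s:geometry} attaches a network to a subvariety of a totally degenerate
abelian variety. Theorem \ref{thm:main} and its corollary are deduced in
Section \ref{s:proof}, and Section \ref{s:epilogue} lists some questions that
the method leaves open.

\section{Motivation and relation to earlier methods}\label{s:motivation}

Nothing in this section is used in the proofs.

\subsection{Conservation laws}
The slopes of a network form a flow with values in $E=\Q^g$. There are many
more conserved quantities. Think of a position $x\in\R^g$ as a matrix with $g$
rational rows, by expanding its coordinates in a basis of $\R$ over $\Q$.
Crossing an edge $e$ changes this matrix by a matrix of rank one whose image is
spanned by $u_e$. Let $W(x)\in\bigwedge E$ be a combination of wedge products
of columns of $x$. Then $u_e\wedge W(x)$ has the same value at both ends of
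$e$, and these values again add up to zero at each vertex. So, wherever
positions are well defined, we may multiply the flow by $W$.

Positions are well defined on any part of the graph whose diameter, measured by
rank, is small compared with $\sigma$. A flow supported on such a part
contributes nothing to the class $[G]$. If the $W$'s were flexible enough to
give a partition of unity, we could cut the flow into such pieces and conclude
that $[G]=0$.

They are not that flexible in general. If $W$ has degree $m$, then
$$\sum_{j=0}^{m+1}(-1)^j\binom{m+1}{j}W(jx)=0,$$
so $W$ cannot separate one of the points $jx$ from all the others, however far
apart they are. On the other hand, \emph{two} distant clusters can be separated
in degree logarithmic in their size. This is a Bezout identity, and it plays
the part that partial fractions play at the nodes in \cite{AEK}. Multiplying
such identities, we can separate a moderate number of clusters. Hence a
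partition of unity exists unless, around some vertex, the number of clusters is
a power of $r$ at each scale $r$. There are about $\log\sigma$ scales, and this
accounts for the shape of $N(\sigma)$.

\subsection{Other approaches}\label{ss:other}
The critical locus of a pencil gives a curve in $X$ of gonality at most
$\delta(X)$. On a very general abelian variety, Martin's theorem \cite{Ma}
therefore yields $\delta(X)\geq\lceil2g/3\rceil+1$. For smooth $X$ with ample
normal bundle in any abelian variety, Javanpeykar, Kr\"amer, Lehn and Maculan
\cite{JKLM} bound $|\chi_{\rm top}(X)|$ from below by $g$ and by roughly
$2^{\min(\dim X,\sqrt g)}$. The latter estimate is better than ours for smooth
subvarieties of large dimension, but it is bounded for $X$ of fixed dimension
and does not cover singular subvarieties. Engel and Schreieder \cite{ES},
building on \cite{EGFS}, use graphs attached to degenerations to obtain
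exponential lower bounds for the algebraic multiples of minimal classes. Those
are divisibility statements about degrees, and they do not bound Euler
characteristics.

Several ingredients below have precedents. The flows $u_e\wedge W(x)$ are
tropical versions of the adjoint forms in Pirola's method \cite{Pi}, and are
related to the determinantal invariants of Zharkov \cite{Zh} and of Sheridan
and Smith \cite{SS}. The matching condition along edges is an exterior version
of that of Goresky, Kottwitz and MacPherson \cite{GKM}. The choice of a scale
at each vertex follows the ball-growing arguments of Gromov \cite{Gr} and of
Linial and Saks \cite{LS}. Distributing critical points among the vertices of a
tropicalization is familiar from likelihood geometry \cite{ABFKST}. Finally,
Example \ref{ex:jac} is a rank analogue of the theorem of Buser and Sarnak
\cite{BS} that Jacobians have short periods.

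\section{The combinatorial side: wide networks are large}\label{s:networks}

The aim of this section is the following statement.

\begin{theo}\label{thm:network}
Let $\sigma\geq16$. A $\sigma$-wide network $G$ with $[G]\neq0$ has at least
$N(\sigma)$ branch vertices.
\end{theo}

\subsection{Reduction to branch vertices}

\begin{lemma}\label{l:reduce}
Let $G$ be as in the theorem. There is a connected $\sigma$-wide network with
nonzero class whose total number of vertices is at most the number of branch
vertices of $G$.
\end{lemma}

\begin{proof}
Delete the edges of slope zero. Let $v$ be a vertex which is not a branch
vertex. The displacement of a loop at $v$ is a period of rank at most $1$,
hence zero, so we may delete these loops without changing the class. If no edge
remains at $v$, delete $v$.

Otherwise, let $e_1,\dots,e_m$ be the edges leaving $v$, with endpoints $v_i$,
slopes $b_iu$ and displacements $\tau_i\in\R u$. Here $\sum b_i=0$. Remove $v$
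and these edges, and for $2\leq i\leq m$ insert an edge from $v_1$ to $v_i$
with slope $b_iu$ and displacement $\tau_i-\tau_1$. The slopes still add up to
zero at each vertex, and every period of the new network is a period of the old
one. The class is unchanged, since
$$\sum_{i\geq2}b_iu\otimes(\tau_i-\tau_1)=\sum_{i\geq1}b_iu\otimes\tau_i.$$
No new branch vertex is created, because the direction $u$ was already present
at every $v_i$. Repeat until only branch vertices remain, and take a connected
component with nonzero class.
\end{proof}

From now on $G$ is connected and $\sigma$-wide, with $[G]\neq0$. We write $V$
for its vertex set and $n=|V|$, and we must show that $n\geq N(\sigma)$.

\subsection{Charts and sections}
For $v,w\in V$, let $d(v,w)$ be the least rank of the displacement of a walk
from $v$ to $w$. This is an integer-valued pseudometric, and adjacent vertices
are at distance at most $1$. Let $B(y,r)=\{v\in V: d(y,v)\leq r\}$.

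Suppose that $2r+1<\sigma$. For $v\in B(y,r)$, let $x_y(v)\in\R^g$ be the
displacement of a walk from $y$ to $v$ which has rank $d(y,v)$. It is unique,
since two choices differ by a period of rank at most $2r$. In particular
$x_y(y)=0$.

\begin{lemma}\label{l:chart}
Let $2r+1<\sigma$ and $v,w\in B(y,r)$.
\begin{enumerate}
\item If $e$ is an edge from $v$ to $w$, then $x_y(w)-x_y(v)=\tau_e$.
\item If $2r+d(v,w)<\sigma$, then $\rk(x_y(w)-x_y(v))=d(v,w)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\xi$ is the displacement of a walk from $v$ to $w$, then
$x_y(w)-x_y(v)-\xi$ is a period of rank at most $2r+\rk(\xi)$. It vanishes when
this number is less than $\sigma$. Take $\xi=\tau_e$ for (1), and $\xi$ of
least rank for (2).
\end{proof}

Put $E=\Q^g$ and $\Lambda=\bigwedge E$.

\begin{defi}
A {\bf section} is a function $f:V\to\Lambda$ such that
$f(w)-f(v)\in u_e\wedge\Lambda$ for every edge $e$ from $v$ to $w$. It is {\bf
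local} if it vanishes outside some ball $B(y,r)$ with $2r+1<\sigma$.
\end{defi}

Sections form a ring $\cO$ under the pointwise wedge product, and $\cO$
contains $\Lambda$ as the constants. The finite sums of local sections form a
two-sided ideal $\cL\subset\cO$. The hypothesis on the class says that $\cL$
contains few constants.

\begin{lemma}\label{l:obstruction}
There is a nonzero vector $c\in E$ such that
$\cL\cap\Lambda\subset c\wedge\Lambda$.
\end{lemma}

\begin{proof}
Since $[G]\neq0$, there is a $\Q$-linear map $\alpha:\R^g\to\Q$ such that
$c=\sum_e\alpha(\tau_e)u_e$ is nonzero. Write $e^-$ and $e^+$ for the source
and target of $e$. For a section $f$ we have
$u_e\wedge f(e^-)=u_e\wedge f(e^+)$, so the sum
$$\textstyle\int f=\sum_e\alpha(\tau_e)\,u_e\wedge f(e^-)\ \in\ \Lambda$$
does not depend on the orientations chosen.

Suppose that $f$ vanishes outside $B(y,r)$, where $2r+1<\sigma$. Then
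$u_e\wedge f(e^-)=0$ unless both ends of $e$ lie in the ball. Let $h$ be the
function $\alpha\circ x_y$ on the ball, extended by zero. Lemma
\ref{l:chart}(1) gives
$$\int f=\sum_e\bigl(h(e^+)-h(e^-)\bigr)\,u_e\wedge f(e^-)
=-\sum_{v\in V}h(v)\Bigl(\sum_{e^-=v}u_e\Bigr)\wedge f(v)=0,$$
where the inner sum is over all oriented edges leaving $v$. Thus $\int$
vanishes on $\cL$. For a constant $\phi$ we have $\int\phi=c\wedge\phi$, and
the kernel of multiplication by $c$ is $c\wedge\Lambda$.
\end{proof}

\subsection{Large ideals}
The algebra $\Lambda$ has many nilpotents, so we need a measure of size for its
ideals which behaves well under products. For a graded vector space $M$, let
$H_M(t)=\sum_m\dim(M_m)t^m$.

\begin{defi}
For a graded ideal $J\subset\Lambda$ and $0<\theta<1$, the {\bf defect} of $J$
is
$$\eps_\theta(J)=\sum_{m=0}^g\theta^m(1-\theta)^{g-m}\dim(\Lambda/J)_m
=\frac{H_{\Lambda/J}(t)}{(1+t)^g},\qquad t=\frac{\theta}{1-\theta}.$$
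\end{defi}

\begin{lemma}\label{l:defect}
Let $J,J'\subset\Lambda$ be graded ideals.
\begin{enumerate}
\item If $J\subset J'$ then $\eps_\theta(J')\leq\eps_\theta(J)$. In general,
$\eps_\theta(J\cap J')\leq\eps_\theta(J)+\eps_\theta(J')$.
\item If $\theta+\theta'<1$, then
$\eps_{\theta+\theta'}(JJ')\leq\eps_\theta(J)+\eps_{\theta'}(J')$. In
particular, $\eps_\theta(J)$ is a nonincreasing function of $\theta$.
\item If $0\neq c\in E$, then $\eps_\theta(c\wedge\Lambda)=1-\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is clear, and (3) holds because
$H_{\Lambda/c\wedge\Lambda}(t)=(1+t)^{g-1}$.

For (2), order the standard monomials of $\Lambda$, indexed by subsets
$I\subset\{1,\dots,g\}$, by the weight $\sum_{i\in I}2^i$. Let $\ini(J)$ be the
set of those $I$ which index the largest monomial of some nonzero homogeneous
element of $J$. It has exactly $\dim J_m$ members of size $m$. So
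$\eps_\theta(J)$ is the probability that $I\notin\ini(J)$, where $I$ contains
each index independently with probability $\theta$. Weights add under disjoint
unions. Therefore, if $I\in\ini(J)$ and $I'\in\ini(J')$ are disjoint, then
$I\cup I'\in\ini(JJ')$.

Now place each index, independently, in $I$ with probability $\theta$, in $I'$
with probability $\theta'$, and in neither set otherwise. Then $I\cup I'$
contains each index independently with probability $\theta+\theta'$. It lies in
$\ini(JJ')$ unless $I\notin\ini(J)$ or $I'\notin\ini(J')$, which proves the
inequality. The last assertion is the case $J'=\Lambda$.
\end{proof}

\subsection{Separating two clusters}
Let $S\subset\R$ be the $\Q$-span of the coordinates of all the $\tau_e$, and
let $D=\Hom_\Q(S,\Q)$. A vector $x\in S^g$ defines a linear map $D\to E$, by
applying a functional to each coordinate. We denote this map by $x$ as well;
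its rank is $\rk(x)$. Put $\cR=\bigwedge(E\oplus D)$. The map
$(\mathrm{id}_E,x):E\oplus D\to E$ induces a homomorphism of graded algebras
$$\cR\to\Lambda,\qquad W\mapsto W(x),$$
which is the identity on $\Lambda\subset\cR$. If $x'-x\in\R u$ with $u\in E$,
then $x$ and $x'$ agree as maps $D\to E/\Q u$, and so
\begin{equation}\label{eq:matching}
W(x')-W(x)\in u\wedge\Lambda\qquad\text{for all }W\in\cR.
\end{equation}

For finite sets $Z,Z'\subset S^g$, define
$$J(Z,Z')=\{\phi\in\Lambda:\ \text{some }W\in\cR\text{ equals $\phi$ on $Z$ and
$0$ on $Z'$}\}.$$
This is a graded ideal. Multiplying the corresponding $W$'s shows that
\begin{equation}\label{eq:product}
J(Z,Z')\,J(Z,Z'')\subset J(Z,Z'\cup Z'').
\end{equation}

\begin{prop}\label{p:separate}
Let $a,b\in S^g$ with $\rk(a-b)=r$. Suppose that $\rk(x-a)\leq\rho$ for all
$x\in Z$ and $\rk(x-b)\leq\rho$ for all $x\in Z'$. Then
$$\eps_\theta(J(Z,Z'))\leq|Z|\,|Z'|\,(1-\theta)^{r-2\rho}.$$
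\end{prop}

\begin{proof}
Choose a subspace $D'\subset D$ of dimension $r$ which $a-b$ maps
isomorphically onto a subspace $E'\subset E$. Write $\Omega=\bigwedge D'$. For
$x\in S^g$, let $x_*:\Omega\to\Lambda$ be the algebra homomorphism induced by
$x|_{D'}$. Set
$$I_Z=\bigcap_{x\in Z}\ker(x-a)_*,\qquad I_{Z'}=\bigcap_{x\in Z'}\ker(x-b)_*.$$
The quotient $\Omega/I_Z$ embeds in a direct sum of $|Z|$ exterior algebras,
each on at most $\rho$ generators. Hence
$H_{\Omega/I_Z}(t)\leq|Z|(1+t)^\rho$ for $t>0$, and likewise for $Z'$.

Identify $\Omega\otimes\Omega$ with $\bigwedge(D'\oplus D')$. Consider the
algebra homomorphisms
$$\Omega\xrightarrow{\ \Delta\ }\Omega\otimes\Omega\xrightarrow{\ m\ }\cR$$
induced by the linear maps $\mu\mapsto(-\mu,\mu)$ and
$(\mu,\nu)\mapsto(\mu-a(\mu))+(\nu-b(\nu))$. They satisfy
$$m\circ\Delta=(a-b)_*,\qquad
m(\xi\otimes\eta)(x)=(x-a)_*\xi\wedge(x-b)_*\eta.$$
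By the second formula, the elements of $m(I_Z\otimes\Omega)$ vanish on $Z$, and
those of $m(\Omega\otimes I_{Z'})$ vanish on $Z'$.

Let $I=\Delta^{-1}(I_Z\otimes\Omega+\Omega\otimes I_{Z'})$. For $\xi\in I$, the
constant $\phi=(a-b)_*\xi$ can then be written as $W+W'$, where $W$ vanishes on
$Z$ and $W'$ vanishes on $Z'$. Thus $W'$ equals $\phi$ on $Z$ and $0$ on $Z'$.
We conclude that $J(Z,Z')$ contains $(a-b)_*I\subset\bigwedge E'$.

Finally, $\Omega/I$ embeds in $(\Omega/I_Z)\otimes(\Omega/I_{Z'})$, the map
$(a-b)_*$ identifies $\Omega$ with $\bigwedge E'$, and $\Lambda$ is the tensor
product of $\bigwedge E'$ with an exterior algebra on $g-r$ generators.
Therefore
$$H_{\Lambda/J(Z,Z')}(t)\leq H_{\Omega/I}(t)\,(1+t)^{g-r}
\leq|Z|\,|Z'|\,(1+t)^{2\rho+g-r}.$$
Divide by $(1+t)^g$ and use $1+t=(1-\theta)^{-1}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:network}}
Let $k$ be as in \eqref{eq:N}, so that $k\geq1$ and $2\cdot8^k\leq\sigma$. Put
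$$s_j=8^j,\qquad K_j=\Bigl(\frac{8^j}{4k^3}\Bigr)^{1/2},\qquad
n_0=1,\qquad n_{j+1}=K_jn_j.$$
Then $n_k=N(\sigma)$. We assume that $n<n_k$, and we construct a graded ideal
$J\subset\Lambda$ which is contained in $\cL$ and has $\eps_{1/2}(J)<\frac12$.
This contradicts Lemma \ref{l:obstruction} and Lemma \ref{l:defect}(1),(3).

\subsubsection*{Step 1: choosing a scale at each vertex}
Define the \emph{level} of $y\in V$ to be the least $j\in\{0,\dots,k-1\}$ such
that $|B(y,s_{j+1})|<n_{j+1}$. It exists because $n<n_k$. A vertex $z$ of level
at least $j$ satisfies $|B(z,s_j)|\geq n_j$. This gives a packing bound:

\smallskip
$(*)$ \emph{Let $y$ have level $j$. If $z_1,\dots,z_m\in B(y,7s_j)$ have level
at least $j$ and are at mutual distances greater than $2s_j$, then $m<K_j$.}
\smallskip

\noindent
Indeed, the balls $B(z_i,s_j)$ are disjoint and lie in $B(y,s_{j+1})$, so
$mn_j<n_{j+1}$. In particular $K_j>1$ for every level $j$ that occurs. Only
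such levels are considered below.

Let $Y_j$ be a maximal set of vertices of level $j$ at mutual distances greater
than $2s_j$. The balls $B(y,2s_j)$, for $y\in Y_j$, cover all vertices of level
$j$. By $(*)$, each $y\in Y_j$ has fewer than $K_j$ points of $Y_j$ within
distance $7s_j$, counting $y$ itself. Greedy colouring therefore splits $Y_j$
into at most $K_j$ \emph{classes}, such that distinct points of one class are
at distance greater than $7s_j$.

\subsubsection*{Step 2: an ideal for each centre}
Fix $y\in Y_j$ and write $s=s_j$. Since $12s<\sigma$, the chart $x_y$ is
defined on $B(y,5s)$, and by Lemma \ref{l:chart}(2) it preserves distances that
are at most $2s$. Let
$$\Sigma_y=\{v\in V:\ d(y,v)=5s\text{ and $v$ has level at least }j\},$$
$$Z_y=x_y(B(y,2s)),\qquad J_y=J\bigl(Z_y,\,x_y(\Sigma_y)\bigr).$$
Choose a maximal set of points $z_1,\dots,z_m\in\Sigma_y$ at mutual distances
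greater than $2s$. Then $m<K_j$ by $(*)$, and we can partition $\Sigma_y$ into
subsets $\Sigma_{y,i}\subset B(z_i,2s)$.

Put $\theta_j=1/(2kK_j^2)=2k^2/s$. Apply Proposition \ref{p:separate} with
$a=0$, $b=x_y(z_i)$, $r=5s$ and $\rho=2s$. We obtain
$$\eps_{\theta_j}\bigl(J(Z_y,x_y(\Sigma_{y,i}))\bigr)
\leq n\,|\Sigma_{y,i}|\,(1-\theta_j)^s\leq n\,|\Sigma_{y,i}|\,e^{-2k^2}.$$
By \eqref{eq:product} and Lemma \ref{l:defect}, it follows that
\begin{equation}\label{eq:Jy}
\eps_{K_j\theta_j}(J_y)\leq n^2e^{-2k^2}.
\end{equation}
This also holds if $\Sigma_y$ is empty, since then $J_y=\Lambda$.

\subsubsection*{Step 3: the ideal $J$}
List the classes of all levels as $C_1,\dots,C_M$, in order of nondecreasing
level, and set
$$J_i=\bigcap_{y\in C_i}J_y,\qquad J=J_M\cdots J_1.$$
If $C_i$ has level $j$, then \eqref{eq:Jy} gives
$\eps_{K_j\theta_j}(J_i)\leq|C_i|\,n^2e^{-2k^2}$. There are at most $K_j$
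classes of level $j$, and $\sum_jK_j^2\theta_j\leq\frac12$. Also
$\sum_i|C_i|\leq n<8^{k(k-1)/4}$. So Lemma \ref{l:defect}(2) yields
$$\eps_{1/2}(J)\leq n^3e^{-2k^2}
\leq\exp\Bigl(\tfrac94(\ln2)\,k(k-1)-2k^2\Bigr)\leq e^{-2}<\tfrac12.$$

\subsubsection*{Step 4: the partition of unity}
It remains to show that $J\subset\cL$. Let $\phi_i\in J_i$ for
$1\leq i\leq M$. Starting from $f_0=1$, we construct sections $f_1,\dots,f_M$
such that
\begin{itemize}
\item $f_i\equiv\phi_i\wedge f_{i-1}$ modulo $\cL$;
\item $f_i$ vanishes on $B(y,2s_j)$ whenever $y\in Y_j$ lies in
$C_1\cup\dots\cup C_i$.
\end{itemize}

Suppose that $f_{i-1}$ has been constructed and that $C_i$ has level $j$. Write
$s=s_j$. By the ordering of the classes, $f_{i-1}$ vanishes at all vertices of
level less than $j$. For each $y\in C_i$, choose $W_y\in\cR$ equal to $\phi_i$
on $Z_y$ and to $0$ on $x_y(\Sigma_y)$, and define
$$b_y(v)=\begin{cases}W_y(x_y(v))\wedge f_{i-1}(v)&\text{if }v\in B(y,5s),\\
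0&\text{otherwise.}\end{cases}$$
We claim that $b_y$ is a section. For an edge with both ends in $B(y,5s)$, the
matching condition follows from Lemma \ref{l:chart}(1) and \eqref{eq:matching}.
If an edge has exactly one end $v$ in the ball, then $d(y,v)=5s$. Either $v$
has level less than $j$, and $f_{i-1}(v)=0$; or $v\in\Sigma_y$, and
$W_y(x_y(v))=0$. So $b_y$ vanishes at both ends of the edge. This proves the
claim, and $b_y$ is local because $10s+1<\sigma$.

Now put $f_i=\phi_i\wedge f_{i-1}-\sum_{y\in C_i}b_y$. It vanishes wherever
$f_{i-1}$ does. Let $y\in C_i$ and $v\in B(y,2s)$. Then
$b_y(v)=\phi_i\wedge f_{i-1}(v)$. Every other $y'\in C_i$ has $d(y',v)>5s$, so
$b_{y'}(v)=0$. Hence $f_i(v)=0$, as required.

The balls $B(y,2s_j)$ cover $V$, so $f_M=0$. Since $\cL$ is an ideal, we
conclude that $\phi_M\wedge\dots\wedge\phi_1\in\cL$. Thus $J\subset\cL$, and
the theorem is proved.\qed

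\section{The geometric side: from subvarieties to networks}\label{s:geometry}

\subsection{The critical locus}\label{ss:critical}
In this subsection $A$ is an abelian variety of dimension $g\geq2$ over an
algebraically closed field of characteristic zero, and $U=H^0(A,\Omega_A^1)$.
For an irreducible subvariety $X\subsetneq A$, consider the projectivized
conormal bundle
$$\cC_X=\{(x,[\omega])\in X_{\rm reg}\times\PP(U):\ \omega|_{T_xX}=0\}.$$
It is smooth and irreducible of dimension $g-1$. Let $p:\cC_X\to X$ and
$\gamma:\cC_X\to\PP(U)$ be the projections. The Gauss degree $\delta(X)$ is the
degree of $\gamma$, taken to be zero if $\gamma$ is not dominant. It is
invariant under extension of the ground field. The following fact is well
known.

\begin{lemma}\label{l:simple}
If $A$ is simple, then $\delta(X)>0$.
\end{lemma}

\begin{proof}
A curve in a fibre $\gamma^{-1}([\omega])$ would give a smooth projective curve
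$C$ with a nonconstant map to $A$ along which $\omega$ pulls back to zero. But
$\mathrm{Jac}(C)\to A$ is surjective since $A$ is simple, so the pullback of
one-forms is injective. Hence $\gamma$ has finite fibres, and it is dominant
for reasons of dimension.
\end{proof}

\begin{lemma}\label{l:critical}
Suppose that $\dim X>0$ and $\delta(X)>0$. For all $(\omega,\omega')$ in a
dense Zariski open subset of $U\times U$, there exist a smooth connected
projective curve $C$, a nonconstant morphism $f:C\to A$, and a nonconstant
rational function $t$ on $C$, such that
$$f^*\omega=t\cdot f^*\omega'\qquad\text{and}\qquad\deg t\leq\delta(X).$$
\end{lemma}

\begin{proof}
The map $p$ is nonconstant, so $dp$ is nonzero outside a proper closed subset
of $\cC_X$. Hence there is a dense open set $O\subset\PP(U)$ over which
$\gamma$ is finite \'etale of degree $\delta(X)$ and $dp$ is nowhere zero. For
a general pair $(\omega,\omega')$, the point $[\omega]$ lies in $O$, and the
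tangent direction at $[\omega]$ of the line $L=\{[\omega-t\omega']\}$ lifts to
directions which are not killed by $dp$.

Let $C$ be the smooth projective model of a component of
$\gamma^{-1}(L\cap O)$ that meets the fibre over $[\omega]$. Let $f$ be induced
by $p$, and let $t$ be the pullback of the coordinate on $L$. Then $f$ is
nonconstant and $1\leq\deg t\leq\delta(X)$. At a general point of $C$ the form
$\omega-t\omega'$ vanishes on the tangent space of $X$, which contains the
image of $df$. So $f^*\omega=t\cdot f^*\omega'$.
\end{proof}

\subsection{The graph of the critical locus}
Let $K$ be the Novikov field of series $\sum c_iT^{a_i}$, with $c_i\in\C$,
$a_i\in\R$ and $a_i\to+\infty$. It is complete and algebraically closed. We
write $\val$ for its valuation and $|\cdot|=e^{-\val}$; the nonzero constants
have absolute value $1$. Analytic spaces are taken in the sense of Berkovich
\cite{Be}.

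An abelian variety $A$ over $K$ is \emph{totally degenerate} if
$A^{\rm an}=(\mathbb{G}_m^g)^{\rm an}/\Pi$, where $\Pi\subset(K^*)^g$ is a
subgroup which $\val$ maps isomorphically onto a lattice in $\R^g$; see
\cite{BL}. We call $A$ \emph{$\sigma$-wide} if in addition every nonzero vector
of $\val(\Pi)$ has rank at least $\sigma$. Let $z_1,\dots,z_g$ be the
coordinates on the torus. The space $U$ then consists of the forms
$\omega_a=\sum a_i\,dz_i/z_i$ with $a\in K^g$.

We use the following facts about a smooth connected projective curve $C$ over
$K$. There is a finite set of type 2 points of $C^{\rm an}$ whose complement is
a disjoint union of open balls and finitely many open annuli. These points and
annuli are the vertices and edges of a connected graph, the skeleton, onto
which $C^{\rm an}$ retracts; the length $\ell_e>0$ of an edge is the modulus of
its annulus \cite[\S3]{BPR}. An invertible function on an open ball has
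constant absolute value. On an annulus with coordinate $y$, an invertible
function has the form $cy^u(1+h)$, with $c\in K^*$, $u\in\Z$ and $|h|<1$
\cite[Proposition 2.2]{BPR}. Finally, if $z$ is invertible near a type 2 point,
then the outgoing slopes of $-\log|z|$ at that point add up to zero. This is
\cite[Theorem 5.15]{BPR} when $z$ is rational. The general case follows because
$z$ is, near the point, a rational function times a function $1+h$ with
$|h|<1$.

\begin{prop}\label{p:graph}
Let $A$ be $\sigma$-wide, and let $f:C\to A$ be a nonconstant morphism from a
smooth connected projective curve. Let $a,b\in\C^g$ be vectors whose $2g$
coordinates are algebraically independent over $\Q$. Suppose that
$f^*\omega_a=t\cdot f^*\omega_b$ for a nonconstant rational function $t$ on
$C$. Then there is a $\sigma$-wide network in $\R^g$ with nonzero class and at
most $\deg t$ branch vertices.
\end{prop}

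\begin{proof}
Let $G$ be a skeleton of $C$. The map
$(\mathbb{G}_m^g)^{\rm an}\to A^{\rm an}$ is a topological covering and a local
isomorphism. So $f$ lifts to the universal cover $\tilde C$ of $C^{\rm an}$.
The lift is given by invertible functions $z=(z_1,\dots,z_g)$ on $\tilde C$,
and deck transformations multiply $z$ by elements of $\Pi$.

On a lift of the annulus of an oriented edge $e$, with a coordinate $y$ whose
valuation increases along $e$, write
\begin{equation}\label{eq:units}
z_i=c_i\,y^{u_{e,i}}(1+h_i),\qquad |h_i|<1.
\end{equation}
The vector $u_e\in\Z^g$ does not depend on the lift, and $\val z$ changes by
$\tau_e=\ell_eu_e$ along $e$. The slopes add up to zero at each vertex, since
$\val z$ is constant on open balls. So $G$ is a network. Its periods lie in
$\val(\Pi)$, and hence it is $\sigma$-wide.

Suppose that all the $u_e$ were zero. Then $\val z$ would be constant on
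$\tilde C$, and the elements of $\Pi$ by which $z$ is multiplied would have
valuation zero, hence be trivial. The $z_i$ would descend to analytic functions
on the projective curve $C$, and $f$ would be constant. So some $u_e$ is
nonzero. The image of $[G]$ in $\R^g\otimes_\R\R^g$ is
$\sum\ell_e\,u_e\otimes u_e$, a nonzero positive semidefinite tensor. Thus
$[G]\neq0$.

It remains to count branch vertices. Let $e$ be an edge with $u_e\neq0$. The
operator $y\,d/dy$ does not increase the supremum norm on closed annuli, so
\eqref{eq:units} gives
$$f^*\omega_a=(a\cdot u_e+h)\,\frac{dy}y,\qquad
f^*\omega_b=(b\cdot u_e+h')\,\frac{dy}y,\qquad |h|,|h'|<1$$
on the annulus of $e$. The numbers $a\cdot u_e$ and $b\cdot u_e$ are nonzero
constants. Hence $t$ maps the annulus into the open unit disc centred at
$$\kappa_e=\frac{a\cdot u_e}{b\cdot u_e}\in\C.$$
Let $v$ be a branch vertex, and let $e,e'$ be edges at $v$ with linearly
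independent slopes. The expression
$(a\cdot u_e)(b\cdot u_{e'})-(a\cdot u_{e'})(b\cdot u_e)$ is a nonzero
polynomial in $a$ and $b$ with integer coefficients, so
$\kappa_e\neq\kappa_{e'}$. By continuity, $t(v)\in(\PP^1)^{\rm an}$ lies in the
closures of two distinct residue discs. The only such point is the Gauss point.
So all branch vertices lie in one fibre of the finite morphism
$t:C^{\rm an}\to(\PP^1)^{\rm an}$, and this fibre has at most $\deg t$ points.
\end{proof}

\begin{theo}\label{thm:valued}
Let $A$ be a $\sigma$-wide abelian variety over $K$, with $\sigma\geq16$. If
$X\subsetneq A$ is an irreducible subvariety with $\dim X>0$ and $\delta(X)>0$,
then $\delta(X)\geq N(\sigma)$.
\end{theo}

\begin{proof}
The points of $\C^{2g}$ with algebraically independent coordinates are Zariski
dense in $\C^{2g}$, hence in $K^{2g}$. So we may apply Lemma \ref{l:critical}
to a pair $(\omega_a,\omega_b)$ as in Proposition \ref{p:graph}. The resulting
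network has at most $\delta(X)$ branch vertices, and by Theorem
\ref{thm:network} it has at least $N(\sigma)$.
\end{proof}

\section{Proof of the main theorem}\label{s:proof}

\subsection{Wide degenerations}
Let $M$ be a lattice of rank $g$, and let $Q:M\times M\to\R$ be a symmetric
positive definite pairing. The elements $\mu\mapsto T^{Q(\lambda,\mu)}$, for
$\lambda\in M$, form a lattice in the torus $\Hom(M,K^*)$. The quotient is a
principally polarized abelian variety $A_Q$ over $K$ \cite[\S2]{BL}. The
valuation of the period indexed by $\lambda$ has the same rank as the
$\Q$-linear map $Q(\lambda,\cdot):M\otimes\Q\to\R$. We make two choices,
matching the two cases of Theorem \ref{thm:main}.

(1) Take $M=\Z^g$, and let the entries $Q_{ij}$ with $i\leq j$ be linearly
independent over $\Q$. Then $Q$ is injective as a map
$\mathrm{Sym}^2\Q^g\to\R$. The product $\lambda\mu$ of two nonzero vectors is
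nonzero in $\mathrm{Sym}^2\Q^g$, so $A_Q$ is $g$-wide. Let $\cM$ be the moduli
space of principally polarized abelian varieties of dimension $g$ over
$\overline\Q$.

(2) Let $F$ be the given totally real field and $M$ its ring of integers. Put
$Q(\lambda,\mu)=\Tr(\xi\lambda\mu)$, where $\xi\in F\otimes\R$ is totally
positive and is chosen so that $\nu\mapsto\Tr(\xi\nu)$ is injective on $F$.
Again $A_Q$ is $g$-wide. The ring $M$ acts on $A_Q$ compatibly with the
polarization. Let $\cM$ be the irreducible Hilbert modular variety over
$\overline\Q$ of which $A_Q$ is a $K$-point.

In both cases the values of $Q$ span a $\Q$-vector space of dimension
$\dim\cM$, namely $g(g+1)/2$ or $g$.

\begin{lemma}\label{l:generic}
The $K$-point of $\cM$ defined by $A_Q$ lies over the generic point of $\cM$.
\end{lemma}

\begin{proof}
Let $K_0\subset K$ be the algebraic closure of the residue field of this point,
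so that $A_Q$ is defined over $K_0$. The valuation is nontrivial on $K_0$,
since $A_Q$ does not have good reduction. The uniformization of an abelian
variety exists over the completion of $K_0$ and commutes with extension of
scalars \cite[\S1]{BL}. So the values of $Q$, being valuations of periods, lie
in $\val(K_0^*)$. The valuation is trivial on $\Q$, and elements whose
valuations are linearly independent over $\Q$ are therefore algebraically
independent. Hence $K_0$ has transcendence degree at least $\dim\cM$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $\varphi:A\to A'$ be an isogeny. It identifies the spaces of one-forms and
induces a dominant rational map $\cC_X\dashrightarrow\cC_{\varphi(X)}$ over
$\PP(U)$. So $\delta(\varphi(X))\leq\delta(X)$, and we may replace $A$ by an
isogenous abelian variety.

Every complex abelian variety is isogenous to a principally polarized one.
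Likewise, every complex abelian variety of dimension $g$ with real
multiplication by $F$ is isogenous to a member of the chosen Hilbert modular
family, as one sees from the uniformization of all these families by the same
product of upper half planes. Isogenous abelian varieties can be defined over
the same algebraically closed subfields of $\C$. So we may assume that $A$ is a
complex point of $\cM$ lying over its generic point; this excludes only
countably many proper subvarieties. Such an $A$ has endomorphism algebra $\Q$
or $F$, and is therefore simple. By Lemma \ref{l:simple}, $\delta(X)>0$.

The pair $(A,X)$ is defined over an algebraically closed subfield
$K_1\subset\C$ of finite transcendence degree which contains the function field
of $\cM$. By Lemma \ref{l:generic}, $A_Q$ defines an embedding of this function
field into $K$. Since $K$ is algebraically closed of infinite transcendence
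degree, the embedding extends to $K_1$. After extending scalars along it, $A$
becomes isomorphic to $A_Q$, and $X$ becomes a subvariety of $A_Q$ with the
same dimension and the same Gauss degree. Theorem \ref{thm:valued}, with
$\sigma=g$, gives $\delta(X)\geq N(g)$.\qed

\subsection{Proof of Corollary \ref{cor:main}}
Let $\cP$ be a perverse sheaf on $A$. Its characteristic cycle is a finite sum
$\sum_Zm_Z[T^*_ZA]$ over irreducible subvarieties $Z\subset A$, with
$m_Z\geq0$. The index formula of \cite{FK} states that
\begin{equation}\label{eq:FK}
\chi(A,\cP)=\sum_Zm_Z\,\delta(Z),
\end{equation}
where $\delta(A)=0$ and a point has Gauss degree $1$. For a smooth subvariety
$X$ and $\cP=\C_X[\dim X]$, this reads
$(-1)^{\dim X}\chi_{\rm top}(X)=\delta(X)$, which gives (1).

For (2), suppose that $\cP$ is simple and $\chi(A,\cP)<N(g)$. By \eqref{eq:FK}
and Theorem \ref{thm:main}, only $Z=A$ and points occur in the characteristic
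cycle. So $\cP$ is a shifted local system outside a finite set
\cite[Proposition 5.4.5]{KS}. If this local system is zero, then $\cP$ is a
skyscraper. Otherwise the local system extends to $A$, because $g\geq2$. The
simple perverse sheaf $\cP$ is the intermediate extension of its restriction,
so it is the shift of this extension.

For (3), the decomposition theorem \cite{BBD} expresses $Rf_*\C$ as a direct
sum of shifts of simple perverse sheaves $\cP_j$. For each $j$,
$$\chi(A,\cP_j)\leq\dim H^*(A,\cP_j)\leq\dim H^*(Y,\C)<N(g).$$
By (2), each $\cP_j$ is a skyscraper or a shifted local system. So the sheaves
$R^if_*\C$ are locally constant outside a finite set. The support $f(Y)$ of
$f_*\C$ is irreducible, and is therefore a point or all of $A$.\qed

\section{Epilogue: what remains open}\label{s:epilogue}

We do not know how far $N(g)$ is from the least Gauss degree, and we do not
expect it to be optimal. The positivity of edge lengths entered only once, to
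show that $[G]\neq0$; Theorem \ref{thm:network} allows lengths of either sign.
We also used a single pencil of one-forms. When $\dim X\geq2$, larger linear
systems have critical loci of higher dimension, and their tropicalizations
should carry more information than a graph. It would be interesting to know
whether every divisor on a very general principally polarized abelian variety
has Gauss degree at least $g^{cg}$ for some $c>0$, as the theta divisor does.

The method gives no bound on the gonality of curves in $A$. In Proposition
\ref{p:graph} it was essential that $t$ be a ratio of two invariant one-forms,
since this is what forces all branch vertices into a single fibre of $t$. For
an arbitrary rational function we have no control on their number.

\end{document}
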